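\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{main}{Main Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{notn}[lem]{Notation}
\newtheorem*{conv*}{Convention}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sma}{\wedge}
\newcommand{\mm}{/\!\!/}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}

\title{On the existence of the Smith--Toda complex $V(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Smith--Toda complex $V(n)$ exists at every prime $p>2^n$.
\end{abstract}

\maketitle

\begin{center}Keywords: stable homotopy, $v_n$-periodicity, Smith--Toda complexes\end{center}

\begin{conv*}
All spectra are localized at a prime $p$, and all constructions are homotopy invariant. We put $q=2p-2$ and $H=H\Fp$. A \emph{ring} is an $E_\infty$-ring.
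\end{conv*}

\section{Introduction}

A finite spectrum $X$ has type $n$ if $n$ is the least integer for which the Morava $K$-theory $K(n)_*X$ is nonzero. By the periodicity theorem of Hopkins and Smith \cite{HS}, such an $X$ carries a self-map
\[ v:\Sigma^{m(2p^n-2)}X\to X \]
which induces multiplication by $v_n^m$, and whose cofiber has type $n+1$. The integer $m\geq1$ is the \emph{periodicity} of $v$. The theorem does not say how small $m$ can be.

At the prime $2$ the periodicity is large even for simple complexes. The least periodicity is $4$ for the Moore spectrum \cite{Ad}, and it is $32$ for the resulting cofiber $M(1,4)$ \cite{BHHM}. Bhattacharya, Egger and Mahowald \cite{BEM} showed that it is also $32$ for the type $2$ spectrum $A_1$. Bhattacharya and Egger \cite{BE} then found larger type $2$ spectra on which it is $1$.

The best possible situation is that one can start from $S^0$ and use a self-map of periodicity $1$ at every step. After $n+1$ steps one obtains a \emph{Smith--Toda complex} $V(n)$, that is, a finite spectrum with
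\[ BP_*V(n)\cong BP_*/(p,v_1,\ldots,v_n) \]
as a $BP_*BP$-comodule. Adams \cite{Ad}, Smith \cite{Sm} and Toda \cite{To} constructed $V(1)$, $V(2)$ and $V(3)$ for $p\geq3$, $p\geq5$ and $p\geq7$ respectively, and these ranges are sharp (see \cite{To,Ra}). Nave \cite{Na} proved that $V((p+1)/2)$ does not exist for $p\geq7$.

No further existence result was found for over fifty years. In September 2026, two preprints of OpenAI constructed $V(4)$ at $p=1009$ \cite{O2} and, for each $n$, constructed $V(n)$ at some prime \cite{O1}. Angeltveit \cite{An} points out that the conclusion of \cite{O1} should be existence at all sufficiently large primes, and he constructs $V(4)$ for $p\geq11$. The argument of \cite{O1} takes place in an ultraproduct over the primes and gives no bound on $p$. As far as we know, for $n\geq5$ there has been no specified prime at which $V(n)$ was known to exist. We prove the following.

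\begin{main}\label{mainthm}
Let $n\geq1$ and let $p>2^n$ be a prime. Then there are Smith--Toda complexes $V(0)=S^0/p,\ V(1),\ldots,V(n)$ and cofiber sequences
\[ \Sigma^{2p^i-2}V(i-1)\overset{v}{\longrightarrow}V(i-1)\longrightarrow V(i),\qquad 1\leq i\leq n, \]
in which $v$ is a $v_i$-self-map of periodicity $1$. If $p>2^{n+1}$, then $V(n)$ has a unital, homotopy commutative multiplication. This multiplication is homotopy associative if $p>3\cdot2^n$.
\end{main}

For example, $V(5)$ exists for $p\geq37$ and $V(6)$ exists for $p\geq67$. The range of primes is sharp for $n=1,2$. It is not sharp for $n=3,4$, and we do not know whether $2^n$ can be replaced by a polynomial in $n$.

\begin{cor}\label{greek}
Let $p>2^n$ and $t\geq1$. The Greek letter element $\alpha^{(n)}_t\in Ext^{n,*}_{BP_*BP}(BP_*,BP_*)$ is a permanent cycle in the Adams--Novikov spectral sequence. If it is nonzero, it detects a nonzero element of $\pi_*S^0$.
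\end{cor}

\begin{notn}
We fix $n\geq1$ and $p>2^n$, so $p$ is odd. We write $[a,b]$ for the set of integers $j$ with $a\leq j\leq b$. A \emph{weight} is an element of the free abelian group $\Gamma$ on $e_0,\ldots,e_n$, and $e_I=\sum_{j\in I}e_j$. Let $\Gamma^+\subset\Gamma$ be the monoid generated by the weights
\[ e_i-e_I,\qquad 0\leq i\leq n,\quad I\subset[0,i-1]. \]
Define linear forms on $\Gamma$ by
\[ \deg(e_i)=2p^i,\qquad \mu(e_i)=2^i. \]
We have $\mu\geq1$ on each generator of $\Gamma^+$. Hence a weight can be written as a sum of two elements of $\Gamma^+$ in only finitely many ways.
\end{notn}

\begin{notn}
A \emph{graded spectrum} is a family $M=(M(\lambda))_{\lambda\in\Gamma}$, and weights add under smash products. We write $S^{d,\lambda}$ for $S^d$ placed in weight $\lambda$, and $\pi_{d,\lambda}M=\pi_dM(\lambda)$. The \emph{excess} of a class or a cell of dimension $d$ and weight $\lambda$ is $d-\deg\lambda$. To forget weights is to take the wedge of all the $M(\lambda)$.
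\end{notn}

\subsection{Outline}
The ring obtained by killing an even class $x$ agrees with the cofiber of multiplication by $x$ until the $p$-th extended power of the new cell appears. We will therefore find $V(n)$ as a low filtration of a ring with $n+1$ odd cells. The difficulty is to produce the attaching classes $b_i\in\pi_{2p^i-2}V(i-1)$.

In Section~\ref{one} we construct a graded ring $R_i$ which carries the universal sequence of such classes $b_0,\ldots,b_i$, and an $R_i$-module $K_i$ which is the universal form of $V(i)$. In Section~\ref{two} we compare these with strictly commutative $\Fp$-algebras. We show that $K_i$ has a vanishing line, and that near this line the mod $p$ homotopy of $K_i$ is algebraic.

A commutative $\Fp$-algebra has a Frobenius endomorphism. Applied to the universal $b_i$, it gives an algebraic class of dimension $2p^{i+1}-2$. In Section~\ref{three} we use the vanishing line to lift this class to homotopy. In Section~\ref{four} we define $b_{i+1}$ to be the image of the lift in $\pi_*V(i)$. Steinberger's formula for Dyer--Lashof operations in the dual Steenrod algebra shows that $b_{i+1}$ is detected by $v_{i+1}$.

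\subsection{Use of earlier ideas}
Three ideas are taken from \cite{O1}. They are to obtain $b_{i+1}$ from a $p$-th power operation on $b_i$, to work over a universal algebra of coefficients, and to prove a connectivity estimate after passing to its Koszul complex. We use none of the results of that paper. Filtered rings at a fixed prime take the place of its ultraproduct. The lift of an algebraic Frobenius takes the place of its equivariant localization, completion and normalization.

The algebraic models are the nonconnective derived symmetric algebras that go back to Illusie \cite{Il}; see Priddy \cite{Pr} for the cosimplicial case. Appendix~\ref{appendix} proves the facts about them that we need.

We also use two classical computations. First, for a spectrum $X$, put $D_jX=(X^{\sma j})_{h\Sigma_j}$, and let $\PP X=\bigvee_{j\geq0}D_jX$ be the free ring on $X$. We call $j$ the \emph{polynomial degree}. In polynomial degrees less than $p^2$, the algebra $H_*\PP X$ is free graded commutative on the classes
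\begin{equation}\label{DL}
x\quad\text{and}\quad\beta^\epsilon Q^rx\qquad(\epsilon\in\{0,1\},\ 2r>|x|),
\end{equation}
where $x$ runs through a basis of $H_*X$. The operation $\beta^\epsilon Q^r$ is additive, raises dimension by $rq-\epsilon$, and multiplies polynomial degree by $p$. See \cite[Theorem~I.4.1]{CLM} and \cite[Section~IX.2]{BMMS}. Second, the conjugate Milnor generators of $H_*H$ satisfy Steinberger's formula \cite[Theorem~III.2.3]{BMMS}
\begin{equation}\label{steinberger}
Q^{p^i}\overline\tau_i=\overline\tau_{i+1}\qquad(i\geq0).
\end{equation}

\section{Construction of the universal tower}\label{one}

A \emph{filtered ring} is an $E_\infty$-algebra, for Day convolution, in sequences
\[ F_0A\to F_1A\to F_2A\to\cdots \]
of graded spectra. We put $F_kA=0$ for $k<0$, and we also write $A$ for the colimit. A ring with no stated filtration has the constant one.

Given $x\in\pi_{d,\lambda}F_wA$, let $X$ be $S^{d,\lambda}$ placed in filtrations $\geq w$, and put
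\[ A\mm x=A\sma_{\PP X}S^0. \]
Here $X$ maps to $A$ by $x$ and to $S^0$ by zero. We say that $A\mm x$ is obtained by attaching a cell of dimension $d+1$, weight $\lambda$ and filtration $w$.

\begin{lem}\label{cone}
If $d$ is even and $w\geq1$, then for $k<p$ there is a cofiber sequence
\[ S^{d,\lambda}\sma F_{k-w}A\overset{x}{\longrightarrow}F_kA\longrightarrow F_k(A\mm x), \]
natural in $k$ and in the pair $(A,x)$.
\end{lem}

\begin{proof}
Let $C$ be the cofiber of the multiplication $X\sma\PP X\to\PP X$. Since $d$ is even and $j!$ is invertible for $j<p$, the map $X\sma D_{j-1}X\to D_jX$ is an equivalence for $1\leq j<p$. So the fiber of the $\PP X$-module map $C\to S^0$ vanishes in filtrations less than $pw$. By the bar construction, this remains true after applying $A\sma_{\PP X}-$.
\end{proof}

Put $w_0=1$ and $w_i=2^{i-1}$ for $i\geq1$, and write $w(I)=\sum_{j\in I}w_j$. For $0\leq i\leq n$ we have
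\[ w([0,i-1])\leq w_i\qquad\text{and}\qquad w([0,i])=2^i<p. \]
A \emph{tower of height $i$} over a graded ring $R$ is a filtered ring obtained from $R$ by attaching cells $t_0,\ldots,t_i$ in order, where $t_j$ has dimension $2p^j-1$, weight $e_j$ and filtration $w_j$. We let $t_I$ denote a cell of weight $e_I$ and excess $-|I|$.

\begin{lem}\label{tower}
Let $U$ be a tower of height $i\leq n$ over $R$. For $k<p$, the $R$-module $F_kU/F_{k-1}U$ is built from one free cell $t_I$ for each $I\subset[0,i]$ with $w(I)=k$. In particular $F_0U=R$, and $F_kU\to F_{p-1}U$ is an equivalence for $w([0,i])\leq k<p$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{cone} to each of the cells $t_j$ in turn.
\end{proof}

We now define graded rings $R_i$, and towers $U_i$ of height $i$ over them, for $-1\leq i\leq n$. We will write
\[ K_i=F_{p-1}U_i. \]
Start with $R_{-1}=U_{-1}=S^0$. Suppose that $U_{i-1}$ has been defined. By Lemma~\ref{tower}, $K_{i-1}$ is a finite cell $R_{i-1}$-module whose first cell is the unit. Let $K_{i-1}^\vee$ be its $R_{i-1}$-linear dual, and let $R_i$ be the free $R_{i-1}$-algebra on
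\[ E_i=S^{2p^i-2,e_i}\sma K_{i-1}^\vee. \]
Put $B_i=R_i\sma_{R_{i-1}}U_{i-1}$. Coevaluation, followed by the inclusion $E_i\to R_i$, gives a class
\[ u_i\in\pi_{2p^i-2,e_i}(R_i\sma_{R_{i-1}}K_{i-1})\cong\pi_{2p^i-2,e_i}F_{w_i}B_i. \]
We define $U_i=B_i\mm u_i$.

The module $E_i$ has one cell for each $I\subset[0,i-1]$. So $R_i$ is obtained from $R_{i-1}$ by attaching, in filtration $0$, cells
\begin{equation}\label{coefficients}
c_{i,I}\quad\text{of weight } e_i-e_I\text{ and excess }|I|-2.
\end{equation}
The cell $c_{i,\emptyset}$ is dual to the unit and is attached last. Collapsing all the other cells of $E_i$ takes $u_i$ to $c_{i,\emptyset}\cdot1$.

The cell $c_{0,\emptyset}$ has dimension $0$. The others have positive dimension, because
\begin{equation}\label{dimension}
\sum_{j<i}(2p^j-1)<2p^i-2\qquad(i\geq1).
\end{equation}
Thus $R_i$, $U_i$ and $K_i$ are connective. They vanish in weights outside $\Gamma^+$, and they equal $S^0$ in weight $0$.

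\section{An algebraic model of $K_i$ and its vanishing line}\label{two}

A \emph{model} is a $\Gamma^+$-graded cosimplicial simplicial $\Fp$-vector space whose normalization, in each weight, vanishes in large cosimplicial degrees. Tensor products and symmetric powers of models are formed levelwise. A model $M$ has a realization $|M|$. This is a graded $H$-module, and its homotopy in excess $e$ is the degree $e$ homology of the total complex of $M$. Realization is symmetric monoidal and takes short exact sequences to cofiber sequences (see Appendix~\ref{appendix}).

\begin{defn}
A \emph{modeled ring} consists of a filtered ring $A$, a commutative algebra $A^\flat$ in models with an exhaustive multiplicative filtration by submodels, and a map of filtered rings $A\to|A^\flat|$.
\end{defn}

Cells of nonzero weight $\lambda\in\Gamma^+$ can be attached to modeled rings. Given $x\in\pi_{d,\lambda}F_wA$, choose a model $X$ concentrated in weight $\lambda$ with $|X|\simeq H\sma S^{d,\lambda}$, and a map $X\to F_wA^\flat$ which represents the image of $x$. Appendix~\ref{appendix} shows that this is possible. Let $CX$ be the simplicial cone on $X$ and let $\Sigma X=CX/X$. Put
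\[ (A\mm x)^\flat=A^\flat\otimes_{\Sym X}\Sym CX, \]
with $CX$ in filtration $w$. Levelwise, this is a polynomial algebra over $A^\flat$ on a basis of $\Sigma X$. Since $|CX|\simeq0$, we obtain a map $A\mm x\to|(A\mm x)^\flat|$. The construction commutes with base change along maps of modeled rings.

Both $A\mm x$ and its model have a second multiplicative filtration $G$, in which the old ring lies in $G_0$ and the new cell lies in $G_1$. This filtration is finite in each weight, and the comparison map preserves it. Since $x$ lies in $G_0$, the map induced on the $j$-th $G$-quotient of $F_k$ is
\begin{equation}\label{count}
F_{k-jw}A\sma D_jS^{d+1,\lambda}\longrightarrow|F_{k-jw}A^\flat|\sma_H|\Sym^j\Sigma X|.
\end{equation}
For $j<p$ we have $H\sma D_jS^{d+1,\lambda}\simeq|\Sym^j\Sigma X|$, as $j!$ is invertible. Taking $|A^\flat|$ in place of $A$, we conclude that
\begin{equation}\label{lowfiltration}
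F_k(|A^\flat|\mm x)\overset{\simeq}{\longrightarrow}|F_k(A\mm x)^\flat|\qquad\text{if }w\geq1\text{ and }k<p.
\end{equation}
So Lemmas~\ref{cone} and~\ref{tower} also hold for realizations of models, compatibly with the comparison maps.

Start from the modeled ring $S^0\to|\Fp|=H$ and repeat the cell attachments of Section~\ref{one}. We obtain models $R_i^\flat$, $B_i^\flat=R_i^\flat\otimes_{R_{i-1}^\flat}U_{i-1}^\flat$ and $U_i^\flat$, and we put $K_i^\flat=F_{p-1}U_i^\flat$. We write
\[ X_i\longrightarrow F_{w_i}B_i^\flat \]
for the chosen representative of $u_i$.

\begin{defn}
For a graded spectrum $M$ supported on $\Gamma^+$, write $M\geq c$ if $\pi_{d,\lambda}M=0$ whenever
\[ \mu(\lambda)<p^2\qquad\text{and}\qquad d-\deg\lambda+\frac{3\mu(\lambda)}{p}<c. \]
A map $M\to M'$ to a graded $H$-module is \emph{$c$-accurate} if $H\sma M\geq-c$ and the fiber of $H\sma M\to M'$ is $\geq q-c$.
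\end{defn}

If $M\geq c$ and $N\geq c'$, then $M\sma N\geq c+c'$, and likewise for smash products over $H$. The target of a $c$-accurate map is $\geq-c$. It follows that if $M\to M'$ is $c$-accurate and $N\to N'$ is $c'$-accurate, then $M\sma N\to M'\sma_HN'$ is $(c+c')$-accurate. An extension of $c$-accurate maps is $c$-accurate.

\begin{lem}\label{onecell}
Let $X$ be a model concentrated in a weight $\lambda\neq0$, with $|X|\simeq H\sma S^{d,\lambda}$. Let $x$ be the generator and let $e$ be its excess. The map $\PP S^{d,\lambda}\to|\Sym X|$ is $0$-accurate if $e\geq0$, and $1$-accurate if $e=-1$. If $e=-2$, the induced map on cofibers of multiplication by $x$ is $0$-accurate.
\end{lem}

\begin{proof}
Let $M\to M'$ be the map in question and let $c$ be the asserted constant. Since $\mu(\lambda)\geq1$, only polynomial degrees less than $p^2$ matter.

The generators in \eqref{DL} other than $x$ have weight $p\lambda$ and excess $e+rq-\epsilon$ with $2r>e$. As $e\geq-2$, we have $r\geq0$, so this excess is at least $-3$. Also $3\mu(p\lambda)/p\geq3$. Hence the algebra on these generators is $\geq0$. The class $x$ is exterior if $e=-1$. If $e=-2$ it is polynomial, and passing to the cofiber removes it. In every case $H\sma M\geq-c$.

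By Lemma~\ref{whitehead}, the fiber of $H\sma M\to M'$ has a convergent filtration whose associated graded is a retract of $\bigvee_{a\geq1}M'\sma_HY^{\sma_Ha}$. Here $Y$ has weight $p\lambda$ and excess at least $e+q-1$, so $Y\geq q$. In polynomial degree $j$ this expression involves $M'$ only in polynomial degrees less than $j$. By induction on $j$, the fiber is $\geq q-c$ and $M'\geq-c$.
\end{proof}

\begin{prop}\label{accurate}
The maps $K_i\to|K_i^\flat|$ and $U_i\to|U_i^\flat|$ are $\binom{i+1}{2}$-accurate.
\end{prop}

\begin{proof}
We use induction on $i$, the case $i=-1$ being clear. Let $A$ be the modeled ring obtained from $U_{i-1}$ by attaching the cells $c_{i,I}$ with $I\neq\emptyset$. By \eqref{coefficients}, exactly $i$ of these have excess $-1$, and the rest have nonnegative excess. So \eqref{count} and Lemma~\ref{onecell} show that
\[ F_{p-1}A\to|F_{p-1}A^\flat|\qquad\text{and}\qquad A\to|A^\flat| \]
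are $\binom{i+1}{2}$-accurate. Moreover $F_{p-1-w_i}A\to F_{p-1}A$ is an equivalence by Lemma~\ref{tower}, and the same holds for the model.

The ring $B_i$ is obtained from $A$ by attaching the cell $c=c_{i,\emptyset}$. Let $G$ be the corresponding filtration. Its associated graded is $A\sma\PP S^{2p^i-2,e_i}$. On the model it is $A^\flat\otimes\Sym W$, where $|W|\simeq H\sma S^{2p^i-2,e_i}$. In weight $e_i$ everything lies in $G_1$, and the image of $u_i$ in $G_1/G_0$ is $c$.

By Lemma~\ref{cone}, $K_i$ is the cofiber of multiplication by $u_i$ from $F_{p-1-w_i}B_i$ to $F_{p-1}B_i$. By \eqref{lowfiltration}, the same holds for the model. Thus $G$ induces a filtration of the map $K_i\to|K_i^\flat|$ with associated graded
\[ F_{p-1}A\sma(\PP S^{2p^i-2,e_i})/c\longrightarrow|F_{p-1}A^\flat|\sma_H|\Sym W|/c. \]
The first assertion now follows from the case $e=-2$ of Lemma~\ref{onecell}.

For the second, extend $G$ to $U_i$ and $U_i^\flat$ by placing the cell $t_i$ in $G_1$. The associated graded rings are
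\[ A\sma(\PP S^{2p^i-2,e_i}\mm c)\simeq A\qquad\text{and}\qquad A^\flat\otimes\Sym(W\oplus_{X_i}CX_i). \]
The map $|X_i|\to|W|$ is an equivalence, so $|W\oplus_{X_i}CX_i|\simeq0$. By Corollary~\ref{invariance}, the maps $A\to U_i$ and $|A^\flat|\to|U_i^\flat|$ are equivalences in all weights with $\mu<p^2$.
\end{proof}

Let $P_0=S^0\mm p$, with its cell $s_0$ in weight $0$ and filtration $1$. It is connective with $\pi_0P_0=\Fp$, so it has a unique ring map to $H$.

\begin{cor}\label{vanishing}
For $i<n$, the fibers of the maps
\[ K_i\sma S^0/p\longrightarrow|K_i^\flat|\qquad\text{and}\qquad U_i\sma P_0\longrightarrow|U_i^\flat| \]
are $\geq3\cdot2^{n-1}-1$.
\end{cor}

\begin{proof}
Since $\pi_dS^0=0$ for $0<d<q-1$, the fiber of $S^0/p\to H$ is $(q-1)$-connective. The cofiber of $S^0/p\to P_0$ is built from the spectra $D_jS^1$ with $j\geq2$. These are $q$-connective: this follows from \eqref{DL} if $j<p^2$, and it is clear otherwise. So the fiber of $P_0\to H$ is also $(q-1)$-connective. The homotopy groups of both fibers are $\Fp$-vector spaces.

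Smash the Postnikov towers of these fibers with $K_i$ and $U_i$. By Proposition~\ref{accurate}, the fibers of $K_i\sma S^0/p\to K_i\sma H$ and $U_i\sma P_0\to U_i\sma H$ are $\geq q-1-\binom n2$. By the same proposition, so are the fibers in the statement. Finally, $p\geq2^n+1$ and $\binom n2\leq2^{n-1}$, so
\[ q-1-\binom n2\geq2^{n+1}-1-2^{n-1}=3\cdot2^{n-1}-1.\qedhere \]
\end{proof}

\section{A Frobenius class and its lift}\label{three}

For a model $M$, let $M^{(1)}$ be the same model with all weights multiplied by $p$. This does not change the excess of any class. If $M$ is a commutative algebra, then $a\mapsto a^p$ is a map of algebras $M^{(1)}\to M$.

We regard $P_0$ as a modeled ring with $P_0^\flat=\Fp$. For $0\leq i<n$, we use the composite $R_i^{\flat(1)}\to R_i^\flat\to U_i^\flat$ to define
\begin{align*}
P_{i+1}^\flat&=U_i^\flat\otimes_{R_i^{\flat(1)}}U_i^{\flat(1)},\\
N_i^\flat&=U_i^\flat\otimes_{R_i^{\flat(1)}}B_i^{\flat(1)}\cong U_i^\flat\otimes_{U_{i-1}^\flat}P_i^\flat.
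\end{align*}
Thus $P_{i+1}^\flat$ is obtained from $N_i^\flat$ by attaching one cell $s_{i+1}$, of weight $pe_i$ and excess $-1$, along
\begin{equation}\label{frobeniusclass}
X_i^{(1)}\longrightarrow B_i^{\flat(1)}\longrightarrow N_i^\flat.
\end{equation}

We filter these algebras inductively, keeping the filtration of $U_i^\flat$ and placing $s_j$ in filtration $2^j$. For this to make sense, \eqref{frobeniusclass} must land in $F_{2^{i+1}}$. If $i=0$ it lands in $F_0$. In general, $B_i^{\flat(1)}\to N_i^\flat$ takes $R_i^{\flat(1)}$ into $F_0$ and takes the cell $t_j$ to $s_{j+1}$. Since $2^{j+1}\leq4w_j$, it takes $F_k$ into $F_{4k}$. This suffices, as $4w_i=2^{i+1}$ for $i\geq1$.

To lift \eqref{frobeniusclass} to homotopy, we need to know that in the relevant weights a low filtration of $U_i$ is already all of $K_i$.

\begin{lem}\label{weights}
Let $0\leq i<n$ and $J\subset[0,i-1]$, and put
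\[ \lambda=p(e_i-e_J),\qquad m=2^{i+1}-\sum_{j\in J}2^{j+1}. \]
Then $F_kU_i\to K_i$ and $|F_kU_i^\flat|\to|K_i^\flat|$ are equivalences in weight $\lambda$ for $m-1\leq k<p$.
\end{lem}

\begin{proof}
By Lemma~\ref{tower}, it suffices to show that $w(I)<m$ whenever $I\subset[0,i]$ and $\lambda-e_I\in\Gamma^+$. Note that
\[ m=2+\sum_{j\in[0,i-1]\setminus J}2^{j+1}, \]
so the claim is clear if $I\subset\{0\}$. Otherwise let $l=\max I\geq1$. Then $w(I)\leq2^l$.

Define a linear form by $\phi(e_j)=0$ for $j<l-1$ and $\phi(e_j)=w_{j-l+1}$ for $j\geq l-1$. We have $\phi(e_j)\geq\phi(e_{[0,j-1]})$ for all $j$, with equality if $j\geq l$. In particular $\phi\geq0$ on $\Gamma^+$. If $J$ contained $[l-1,i-1]$, we would have $\phi(\lambda)=0$ and so $\phi(\lambda-e_I)<0$. Hence $J$ omits some $j\in[l-1,i-1]$, and $m\geq2+2^l$.
\end{proof}

\begin{prop}\label{lift}
There are modeled rings $P_1,\ldots,P_n$, with the models defined above, such that for $0\leq i<n$
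\[ P_{i+1}=N_i\mm u_{i+1}',\qquad\text{where }N_i=U_i\sma_{U_{i-1}}P_i. \]
Here $u_{i+1}'\in\pi_{2p^{i+1}-2,\,pe_i}F_{2^{i+1}}N_i$ is a lift of the class represented by \eqref{frobeniusclass}.
\end{prop}

\begin{proof}
Suppose that $P_i$ has been constructed, so that $N_i$ is modeled by $N_i^\flat$. For a modeled ring $A$, let $\Phi_k(A)$ be the fiber of $F_kA\to|F_kA^\flat|$. The class \eqref{frobeniusclass} has excess $-2$. So it is enough to show that $\Phi_{2^{i+1}}(N_i)$ has no homotopy in weight $pe_i$ and excess $-3$.

The modeled ring $N_i$ is obtained by attaching $s_1,\ldots,s_i$ to $U_i\sma P_0$, whose model is $U_i^\flat$. Since $2^{i+1}<p$, we may apply Lemma~\ref{cone} and \eqref{lowfiltration} to each of these cells. We find that $\Phi_{2^{i+1}}(N_i)$ has a finite filtration with one quotient for each $J\subset[0,i-1]$. This quotient is $\Phi_m(U_i\sma P_0)$ shifted by weight $pe_J$ and excess $-|J|$, where $m$ is as in Lemma~\ref{weights}. We must therefore examine $\Phi_m(U_i\sma P_0)$ in weight $\lambda=p(e_i-e_J)$ and excess $|J|-3$.

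By Lemma~\ref{cone}, $F_m(U_i\sma P_0)$ is the cofiber of $p:F_{m-1}U_i\to F_mU_i$. By Lemma~\ref{weights}, $\Phi_m(U_i\sma P_0)$ then agrees in weight $\lambda$ with the fiber of $K_i\sma S^0/p\to|K_i^\flat|$. We have $\mu(\lambda)\leq2^ip<p^2$, and
\[ |J|-3+\frac{3\mu(\lambda)}{p}=3\cdot2^i-3+|J|-3\mu(e_J)\leq3\cdot2^{n-1}-3. \]
So the group vanishes by Corollary~\ref{vanishing}.
\end{proof}

Next we relate the cell $s_{i+1}$ to a Dyer--Lashof operation on $t_i$. The relative Frobenius
\[ \rho^\flat:P_{i+1}^\flat\longrightarrow U_i^\flat,\qquad a\otimes b\longmapsto ab^p, \]
is a retraction of graded algebras. It does not preserve the filtration.

\begin{lem}\label{retraction}
For $0\leq i<n$, the map $\iota:U_i\sma P_0\to P_{i+1}$ of unfiltered graded rings has a retraction $\rho$ which covers $|\rho^\flat|$.
\end{lem}

\begin{proof}
We must lift $P_{i+1}\to|P_{i+1}^\flat|\to|U_i^\flat|$ along $U_i\sma P_0\to|U_i^\flat|$, relative to $U_i\sma P_0$. We do so one cell at a time. For $0\leq j\leq i$, the obstruction on $s_{j+1}$ is a class of weight $pe_j$ and excess $-2$ in the fiber of $U_i\sma P_0\to|U_i^\flat|$. Since $-2+3\cdot2^j<3\cdot2^{n-1}-1$, it vanishes by Corollary~\ref{vanishing}.
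\end{proof}

Projection to weight $0$ gives an \emph{augmentation} $R_i\to|R_i^\flat|\to H$. For an $R_i$-algebra $A$, put $\overline A=H\sma_{R_i}A$. The attaching class of $t_j$ in $\overline U_i$ has weight $e_j$, and the $H$-algebra on the earlier cells is zero in this weight. Hence $\overline U_i$ is the free $H$-algebra on classes $t_0,\ldots,t_i$. We also write $s_0$ for a generator of $H_1P_0$.

\begin{lem}\label{leading}
For $0\leq i<n$ there is a class $y\in\pi_{2p^{i+1}-1,\,pe_i}F_{p-1}\overline P_{i+1}$ such that
\[ \overline\rho(y)=a\,Q^{p^i}t_i+a'\,s_0\cdot\beta Q^{p^i}t_i \]
for some $a,a'\in\Fp$ with $a\neq0$.
\end{lem}

\begin{proof}
By Lemma~\ref{cone}, $F_{p-1}\overline N_i$ is built from products of distinct cells among $t_0,\ldots,t_i,s_0,\ldots,s_i$. The coefficient of $e_i$ in the weight of such a product is at most $1$. So $F_{p-1}\overline N_i$ vanishes in weight $pe_i$, and the cell $s_{i+1}$ defines a class $y$. By \eqref{DL}, the two displayed classes span the homotopy of $\overline U_i\sma P_0$ in this dimension and weight. It remains to show that $a\neq0$.

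Map to the models. For weight reasons again,
\[ \Fp\otimes_{R_i^\flat}U_i^\flat=T:=\bigotimes_{j\leq i}\Sym(\Sigma X_j)\qquad\text{and}\qquad\Fp\otimes_{R_i^\flat}P_{i+1}^\flat=T\otimes T^{(1)}. \]
The weight $pe_i$ part of $F_{p-1}(T\otimes T^{(1)})$ is $(\Sigma X_i)^{(1)}$, and $y$ maps to a generator of its homotopy. On this submodel, $\rho^\flat$ is the $p$-th power map to $\Sym^p\Sigma X_i$. By Corollary~\ref{nonzero}, $\overline\rho(y)$ has nonzero image in $\pi_*|T|$. But $s_0$ maps to $\pi_{1,0}|T|=0$. Hence $a\neq0$.
\end{proof}

\section{$V(n-1)$ admits a $1$-periodic $v_n$-self-map}\label{four}

We now forget weights and specialize the universal tower to the sphere. We will construct compatible ring maps $R_i\to S^0$ for $0\leq i\leq n$. Given such a map, put
\[ Z_i=S^0\sma_{R_i}U_i,\qquad V(i)=F_{p-1}Z_i=S^0\sma_{R_i}K_i. \]
By Lemma~\ref{tower}, $V(i)$ is a finite spectrum with one cell $t_I$ for each $I\subset[0,i]$, and
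\begin{equation}\label{constant}
F_kZ_i\simeq V(i)\qquad\text{for }2^i\leq k<p.
\end{equation}
We also put $Z_{-1}=V(-1)=S^0$. By the definition of $R_i$, any class $b_i\in\pi_{2p^i-2}V(i-1)$ determines an extension of $R_{i-1}\to S^0$ to $R_i$ under which $u_i$ goes to $b_i$. Then $Z_i\simeq Z_{i-1}\mm b_i$.

We choose the $b_i$ inductively, together with maps of filtered $U_{i-1}$-algebras
\[ f_i:P_i\longrightarrow Z_i. \]
Let $b_0=p$, and let $f_0$ be the identity. Suppose that $b_i$ and $f_i$ have been chosen and that $i<n$. Since $Z_i$ is a $U_i$-algebra, $f_i$ extends to a map $N_i\to Z_i$. Define
\[ b_{i+1}\in\pi_{2p^{i+1}-2}F_{2^{i+1}}Z_i\cong\pi_{2p^{i+1}-2}V(i) \]
to be the image of $u_{i+1}'$. This class becomes zero in $F_{2^{i+1}}Z_{i+1}$, because $w_{i+1}\leq2^{i+1}$. So the composite $N_i\to Z_i\to Z_{i+1}$ extends over $P_{i+1}$, which gives $f_{i+1}$.

The ring $Z_i$ is connective with $\pi_0Z_i=\Fp$, so there is a unique ring map $\varepsilon:Z_i\to H$. Similarly, $R_i$ is connective and $\pi_0R_i$ is generated by $c_{0,\emptyset}$, so a ring map $R_i\to H$ is determined by its value on this class. The composite $R_i\to S^0\to H$ sends it to $p=0$, and is therefore the augmentation. Thus $H\sma Z_i\simeq\overline U_i$ as filtered rings. By \eqref{dimension}, the group $H_{2p^i-1}V(i)$ is spanned by $t_i$.

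\begin{lem}\label{detect}
For $0\leq i\leq n$, the class $\varepsilon_*(t_i)\in H_*H$ is a nonzero multiple of $\overline\tau_i$ modulo decomposables.
\end{lem}

\begin{proof}
This is clear for $V(0)=S^0/p$. Assume it for some $i<n$. The ring $S^0\sma_{R_i}P_{i+1}$ is connective with $\pi_0=\Fp$, so it has only one ring map to $H$. Smashing this map with $H$ gives a map of $H$-algebras
\[ \theta:\overline P_{i+1}\longrightarrow H\sma H. \]
By uniqueness, $\theta$ factors through $f_{i+1}$, it restricts to $H\sma\varepsilon$ on $\overline U_i$, and $\theta\simeq\theta\,\overline\iota\,\overline\rho$.

Take $y$ as in Lemma~\ref{leading}. The Cartan formula shows that $Q^{p^i}$ preserves decomposables in $H_*H$. So the inductive hypothesis and \eqref{steinberger} give
\[ \theta(y)\equiv a\,Q^{p^i}\varepsilon_*(t_i)\equiv a''\,\overline\tau_{i+1} \]
modulo decomposables, with $a''\neq0$. On the other hand, $y$ lies in filtration $p-1$ and $f_{i+1}$ is a filtered map. Hence $\theta(y)$ lies in the image of $H_{2p^{i+1}-1}V(i+1)$, which is spanned by $\varepsilon_*(t_{i+1})$.
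\end{proof}

\begin{proof}[Proof of Main~Theorem~\ref{mainthm}]
For $1\leq i\leq n$, Lemma~\ref{cone} and \eqref{constant} give a cofiber sequence
\[ \Sigma^{2p^i-2}V(i-1)\overset{v}{\longrightarrow}V(i-1)\longrightarrow V(i), \]
in which $v$ restricts to $b_i$ on the bottom cell. Assume inductively that the bottom cell induces an isomorphism
\[ BP_*/(p,\ldots,v_{i-1})\cong BP_*V(i-1). \]
In dimension $2p^i-2$ this module is spanned by $v_i$. So $BP_*v$ is multiplication by $av_i$ for some $a\in\Fp$.

Suppose that $a=0$. Then the generator of $BP_0V(i-1)$ lifts along the boundary map to a class in $BP_{2p^i-1}V(i)$. The image of this class in mod $p$ homology is a nonzero multiple of $t_i$. It follows that $\varepsilon_*(t_i)$ lies in the image of $BP_{2p^i-1}H$. This group is zero, since $H_*BP$ is concentrated in even dimensions. That contradicts Lemma~\ref{detect}.

So $a\neq0$, and after multiplying $v$ by a unit we may assume $a=1$. As $v_i$ is not a zero divisor, the bottom cell induces an isomorphism of comodules
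\[ BP_*/(p,\ldots,v_i)\cong BP_*V(i). \]

We have $BP_dV(i-1)=0$ for $2p^i-2<d<2(2p^i-2)$. By \eqref{dimension}, a map $\Sigma^{2p^i-2}V(i-1)\to BP\sma V(i-1)$ is therefore determined by its restriction to the bottom cell. Hence $BP\sma v$ is multiplication by $v_i$ as a map of $BP$-modules, and $v$ has periodicity $1$.

Finally, if $2^{n+1}<p$, then \eqref{constant} turns the product
\[ F_{2^n}Z_n\sma F_{2^n}Z_n\longrightarrow F_{2^{n+1}}Z_n \]
into a unital, homotopy commutative multiplication on $V(n)$. The two triple products agree in $F_{3\cdot2^n}Z_n$, and this is again $V(n)$ if $3\cdot2^n<p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{greek}]
The restriction of $v^t$ to the bottom cell of $V(n-1)$ is detected by $v_n^t$. For $0\leq i<n$, the boundary map $V(i)\to\Sigma^{2p^i-1}V(i-1)$ is zero in $BP$-homology. Applying the geometric boundary theorem \cite[Theorem~2.3.4]{Ra} $n$ times shows that $\alpha_t^{(n)}$ is a permanent cycle. It is not the target of a differential, because the shortest possible differential is $d_{2p-1}$ and $n<2p-1$.
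\end{proof}

\appendix
\section{General remarks on models}\label{appendix}

By the Dold--Kan correspondence, a cosimplicial simplicial vector space $M$ is determined by its normalized bicomplex $N^a_bM$, where $a,b\geq0$. Realizing $M$ in the simplicial direction gives a cosimplicial $H$-module, whose limit we call $\Tot M$. If $N^aM=0$ for large $a$, this limit is a finite one. Its homotopy is then the homology of the total complex, in which $N^a_b$ has degree $b-a$. For a model $M$ we define
\[ |M|(\lambda)=\Sigma^{\deg\lambda}\Tot M(\lambda). \]

Models are closed under subobjects, quotients and tensor products. The functor $\Tot$ is lax symmetric monoidal, and on models it is symmetric monoidal by the Eilenberg--Zilber theorem. The shift by $\deg\lambda$ is symmetric monoidal already on graded chain complexes, since $\deg$ is additive and even. This gives the properties of realization used in Section~\ref{two}.

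To represent homotopy classes, fix an integer $e$, put $a_0=\max(0,-e)$, and let $L\geq a_0$. Let $X_{e,L}$ correspond to the bicomplex with basis
\[ z^a\in N^a_{a+e}\quad(a_0\leq a\leq L),\qquad y^a\in N^{a+1}_{a+e}\quad(a_0\leq a<L), \]
whose only nonzero differentials are $\delta z^a=y^a=-\partial z^{a+1}$. Its total homology is spanned by $\sum z^a$. A map out of $X_{e,L}$ is the same as a total cycle of degree $e$ in cosimplicial degrees $\leq L$. So for all large $L$, a given class of excess $e$ in $|M|$ is represented by a map from $X_{e,L}$, placed in the appropriate weight.

We write $\PP_H$ for the free $H$-algebra functor.

\begin{lem}\label{whitehead}
Let $X$ be a model concentrated in one nonzero weight, and put
\[ Y=\bigvee_{r\geq1,\ \epsilon\in\{0,1\}}\Sigma^{rq-\epsilon}|X^{(1)}|. \]
Then $\PP_H|X|$ has a natural decreasing multiplicative filtration whose terms become arbitrarily highly connected in each weight. The projection to the zeroth quotient is the canonical map $\PP_H|X|\to|\Sym X|$. In polynomial degrees less than $p^2$, the associated graded is the $|\Sym X|$-module $|\Sym X|\sma_H\PP_HY$.
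\end{lem}

\begin{proof}
We have $|X|^{\sma_Hj}\simeq|X^{\otimes j}|$ equivariantly. Homotopy orbits commute with geometric realizations and with finite totalizations. So the $j$-th extended power of $|X|$ over $H$ may be computed by applying $V\mapsto(V^{\otimes j})_{h\Sigma_j}$ levelwise to $X$ and then realizing.

Now take the Whitehead filtration $\tau_{\geq s}$ levelwise. It is multiplicative, and its $s$-th quotient realizes to $\Sigma^s|H_s(\Sigma_j;X^{\otimes j})|$. The functors $\tau_{\geq s}((-)_{h\Sigma_j})$ are additive, so they commute with normalization. Hence, if $N^a(X^{\otimes j})=0$ for $a>L$, the $s$-th term of the filtration has homotopy only in excess $\geq s-L$.

Let $V$ be a vector space in dimension $0$. By \eqref{DL}, in polynomial degrees less than $p^2$ the algebra $\bigoplus_jH_*(\Sigma_j;V^{\otimes j})$ is the tensor product of $\Sym V$ with the free graded commutative algebra on the spaces $\beta^\epsilon Q^rV$, for $r\geq1$. This description is natural in $V$ because the operations are additive. In this range the second factor involves only symmetric and exterior powers of degree less than $p$. These are natural retracts of tensor powers, so they commute with realization.
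\end{proof}

\begin{cor}\label{invariance}
Let $X\to X'$ be a map of models concentrated in one nonzero weight. If $|X|\to|X'|$ is an equivalence, then so is $|\Sym^jX|\to|\Sym^jX'|$ for $j<p^2$.
\end{cor}

\begin{proof}
The map is an equivalence on $\PP_H|X|$ and on $Y$. In polynomial degree $j$, the positive quotients in Lemma~\ref{whitehead} involve only symmetric powers of degree less than $j$. The claim follows by induction on $j$.
\end{proof}

\begin{cor}\label{nonzero}
Let $X$ be a model concentrated in one nonzero weight, such that $\pi_*|X|$ is one-dimensional and of excess $-1$. Then the $p$-th power map $X^{(1)}\to\Sym^pX$ is nonzero on homotopy groups.
\end{cor}

\begin{proof}
For large $L$, the model $X_{-1,L}$ maps to both $X$ and $X_{-1,1}$ by maps that realize to equivalences. By Corollary~\ref{invariance}, we may assume that $X=X_{-1,1}$. Then $\Sym X$ is the cobar construction of the Hopf algebra $\Fp[z]$ with $z$ primitive, and the generator is $[z]$. Its image is $[z^p]$. This is a nonzero class, since there are no nonzero coboundaries in cosimplicial degree $1$.
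\end{proof}

\end{document}
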